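\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Auteq}{Auteq}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Li}{Li}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Tw}{\mathsf{Twist}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
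\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}

\begin{document}
\title{Stringy K\"ahler monodromy across the movable cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donovan and Wemyss described derived monodromy on the stringy K\"ahler moduli space of one flopping curve in a complete local Gorenstein terminal $3$-fold. We extend their theorem to an arbitrary terminal $3$-fold and all of its iterated flops at once. The complexified ample cones of the flops glue to a space whose fundamental group acts on the derived category, and loops around the discriminant act by twists in semistable sheaves. For a smooth projective Calabi--Yau $3$-fold this space lies over the whole interior of the movable cone. In that case we prove that the action (1) extends across the walls where a surface contracts to a curve, (2) induces the monodromy of genus zero Gromov--Witten theory across all flops, and (3) need not be faithful.
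\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry predicts that loops in the stringy K\"ahler moduli space (SKMS) of a $3$-fold give symmetries of its derived category. This paper constructs these symmetries on the whole region reached by flops, for any terminal $3$-fold.

The construction rests on one fact about vector bundles. Given a flopping contraction, every rational divisor class is the slope of a relatively rigid bundle, and this bundle stays locally free under every flop over the same base. For a general slope it is tilting. For special slopes the failure is measured by semistable sheaves, and these govern the monodromy.

\subsection{Monodromy for One Contraction}
Let $X\to\Spec R$ contract a single flopping curve, where $R$ is complete local and $X$ is Gorenstein terminal. The SKMS is then a punctured sphere. Building on Toda \cite{T1}, Donovan and Wemyss \cite[1.3]{DW} proved that its fundamental group acts on $\Db(X)$. Two of the punctures act through line bundles, and the others by twists in the members of a helix of sheaves.

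For several curves over a complete local base, an action by mutation functors is due to Iyama--Wemyss \cite{IW}, and Hirano--Wemyss \cite{HW} relate it to stability conditions. For a quasi-projective Gorenstein terminal $3$-fold with a given flopping contraction, Namanya \cite{N}, extending \cite{DW2}, showed that the fundamental groups of the complete local arrangements act globally. Toda \cite{T2} treats certain Calabi--Yau fibrations. The results on flops all fix one contraction. A projective $3$-fold can have infinitely many, on infinitely many birational models, with no common birational base.

\subsection{Monodromy for All Flops}
Let $Y$ be a terminal $3$-fold over $\CC$, projective over a quasi-projective variety $T$. The complete local situation of \S\ref{local} is also allowed. If $Y$ is not Gorenstein then, as in \cite{K2,AC}, sheaves are taken on its canonical covering stack. Write $\Db(Y)$ for the bounded derived category of coherent sheaves, and $N^1=N^1(Y/T)_{\mathbb R}$.

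Let $\cK\subseteq N^1$ be the union of the ample cones of all iterated flops of $Y$, together with the faces that define flopping contractions. Inside $N^1+\ii\cK$ lies a discriminant $\Delta$. It consists of the points $B+\ii\omega$ for which the curves contracted by $\omega$ support a sheaf that is $B$-semistable in the sense of \S\ref{semistable section}. Set
\[
\cU=(N^1+\ii\cK)\setminus\Delta,\qquad \cM=[\,\cU/(\Pic Y\rtimes G)\,],
\]
where $G$ is the group of birational self-maps of $Y$ over $T$ that factor into flops. Full definitions are in \S\ref{models}.

\begin{thm}[\ref{action}, \ref{twist}]\label{main}
There is a homomorphism $\rho\colon\pi_1(\cM)\to\Auteq\Db(Y)$ with the following properties.
\begin{enumerate}
\item Translation by a line bundle $L$ acts by $-\otimes L$.
\item Crossing a wall of $\cK$ with rational real part $B$ acts by an equivalence which sends relatively rigid bundles of slope $B$ to their strict transforms.
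\item At every point $B+\ii\omega$ of $\Delta$, the small clockwise loop in an ample direction acts by a functor $\Tw$ fitting into a functorial triangle
\[
\RHom(\cE,-)\otimes^{\mathbf L}_{\End\cE}\cE\to\mathrm{Id}\to\Tw\to.
\]
Here $\cE$ is the universal noncommutative deformation of the $B$-stable sheaves, and it is perfect.
\end{enumerate}
\end{thm}

For one curve over a complete local base this is \cite[1.3]{DW}; see \ref{calibration}. The proof uses the combinatorics of \cite{IW}, but needs no further analysis of Dynkin types.

\subsection{Calabi--Yau $3$-folds}
Now let $Y$ be a smooth projective Calabi--Yau $3$-fold, and $T$ a point. Then $\cK$ is the interior of the movable cone and $G=\mathrm{Bir}(Y)$ \cite{K1,Ko}. Morrison \cite{M} proposed enlarging this cone by reflecting it in the walls where a surface contracts to a curve. Write $\cM^{\mathrm{ref}}$ for the resulting moduli space, defined in \S\ref{reflected section}.

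\begin{thm}[\ref{reflected}]\label{intro reflected}
The action $\rho$ extends to $\pi_1(\cM^{\mathrm{ref}})$.
\end{thm}

Autoequivalences for such walls go back to Horja \cite{Ho}, and Szendr\H{o}i \cite{Sz} proved braid relations for configurations of ruled surfaces. In \ref{intro reflected} flopping and divisorial walls may meet in any way, provided no surface is contracted to a point.

Each $E\in\Db(Y)$ has a quantum central charge $\Pi_Y(E)$, built from its Mukai vector and the genus zero Gromov--Witten potential. The next result shows that $\rho$ is the action predicted by mirror symmetry.

\begin{thm}[\ref{quantum}]\label{intro quantum}
Let $c$ be a path in $\cU$ from the ample cone of $Y$ to that of $Y'$, and let $\Phi_c$ be its equivalence. Then continuation along $c$ takes $\Pi_Y(E)$ to $\Pi_{Y'}(\Phi_cE)$.
\end{thm}

That the potentials themselves correspond is due to Li--Ruan \cite{LR}, and Nabijou--Wemyss \cite{NW} identified their poles with the arrangement of \cite{IW}. The content of \ref{intro quantum} is that the functors match, along every path. Such matching is known for toric wall crossings \cite{BH}, and monodromy formulae for certain flops appear in \cite{LiR}. On the way we obtain an exact formula for the dimension of every deformation algebra in \cite{DW}, when $X$ is smooth.

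\subsection{Faithfulness}
It is natural to ask whether $\rho$ is injective. In general it is not.

\begin{prop}[\ref{unfaithful}]
For a general complete intersection of five $(1,1)$ divisors in $\PP^4\times\PP^4$, the kernel of $\rho$ is non-trivial.
\end{prop}

We do not determine the kernel, and we prove \ref{intro quantum} only for flopping walls. Also, for compact $Y$ our spaces model only part of the SKMS, since they omit the faces where a surface collapses to a point and the faces that are not big.

\section{Alcoves, Bundles and Stable Sheaves}\label{local}

In this section $f\colon X\to\Spec R$ is a flopping contraction of curves $C_1,\dots,C_n$, where $(R,\mathfrak m)$ is complete local and $X$ is Gorenstein terminal. We use the following facts from \cite{V} without comment. Cohomology of coherent sheaves vanishes in degrees at least two, so $\mathrm H^1$ is right exact. Degree identifies $\Pic X$ with $\ZZ^n$, and nef line bundles are globally generated. The functor $f_*$ is an equivalence between reflexive sheaves and reflexive modules, so $\Pic X\subseteq\mathrm{Cl}(R)$.

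\subsection{The Affine Arrangement}
A general hyperplane section of $f$ is a crepant partial resolution of an ADE singularity \cite{R}, so the $C_i$ are nodes of a Dynkin diagram. Forgetting the other nodes turns each positive root into a cycle $\beta=\sum\beta_iC_i$. The non-zero cycles obtained are the \emph{restricted roots}. The \emph{walls} in $(\Pic X)_{\mathbb R}$ are the hyperplanes $B\cdot\beta=m$ with $m\in\ZZ$, and the components of their complement are the \emph{alcoves}.

The \emph{slope} of a reflexive sheaf or module $V$ is $\mu(V)=\det V/\rk V$. The right mutation of $V\oplus W$ at $V$ replaces $V$ by the kernel of its minimal right $\add W$-approximation. Left mutation is conjugate to this by duality.

\begin{thm}[{\cite{We,IW}; see \cite[\S2--3]{HW}}]\label{IW}\
\begin{enumerate}
\item Every iterated flop $X'\to\Spec R$ of $X$ is Gorenstein terminal, with $\Pic X'=\Pic X$ inside $\mathrm{Cl}(R)$. The ample cones of the $X'$ are the chambers cut out by the hyperplanes $B\cdot\beta=0$.
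\item There is a bijection $A\mapsto M_A$ from alcoves to a mutation class of basic reflexive modules. Each $A$ is a simplex, whose vertices are the slopes of the $n+1$ indecomposable summands of $M_A$. Left and right mutation at a summand agree, and correspond to crossing the opposite facet.
\item For every $X'$, Van den Bergh's tilting bundle on $X'$ pushes forward to some $M_A$.
\end{enumerate}
\end{thm}

The references give the vertices as classes in $K_0(\mathrm{Perf}\,X)$, scaled to have rank one. Rank and determinant identify this group with $\ZZ\oplus\Pic X$ and can be computed away from the curves, which gives the form stated. Note that all the $X'$ have the same walls.

\subsection{Rigid Bundles}
For a complex $E$ supported on the curves, write $[E]$ for its $1$-cycle and set $\chi_B(E)=\chi(E)-B\cdot[E]$. By Riemann--Roch, for any vector bundle $\cV$,
\begin{equation}\label{RR}
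\chi(\cV,E)=\rk\cV\cdot\chi_{\mu(\cV)}(E).
\end{equation}
Let $\cP_A$ be the reflexive sheaf with $f_*\cP_A=M_A$. Set $\Lambda_A=\End_R(M_A)$ and $\Psi_A=\RHom(\cP_A,-)$.

\begin{thm}\label{tilting}
On $X$, and on each of its iterated flops, every $\cP_A$ is a tilting bundle. Each simple $\Lambda_A$-module corresponds to a sheaf, or to a sheaf shifted by $[1]$.
\end{thm}
\begin{proof}
The second statement holds for any basic tilting bundle $\cP$. Indeed, let $S$ correspond to a simple. Since $\mathrm H^2=0$, the spectral sequence with terms $\Ext^p(\cP,\mathcal H^qS)$ degenerates, so these terms have total dimension one. As $\cP$ generates, exactly one $\mathcal H^qS$ is non-zero, and $q=-p\in\{0,-1\}$.

By \ref{IW}(3) the first statement holds for one alcove, so it suffices to cross a facet. Write $\cP=\cP_A=\cV\oplus\cW$, where the slope $v$ of $\cV$ is the vertex opposite the facet. Let the facet lie in the wall $B\cdot\beta=m$, and let $S$ correspond to the simple at $\cV$. By \eqref{RR}, the affine function $B\mapsto\chi_B(S)$ vanishes on the facet and is positive at $v$.

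Suppose that $v\cdot\beta>m$. Then $[S]$ is a negative multiple of $\beta$. So $S$ is a shifted sheaf, and $\Hom(S,\cO_x)=0$ for all closed points $x$. Let $a\colon\cW'\to\cV$ be the minimal right $\add\cW$-approximation. A non-zero map $\cV\to\cO_x$ killing $a$ would give a non-zero submodule of $\Psi_A\cO_x$ whose composition factors are all $\Psi_AS$. This is impossible, so $a$ is surjective and $\cV'=\ker a$ is a vector bundle.

The bundle $\cV'\oplus\cW$ generates, since it generates $\cV$. The approximation property gives $\Ext^1(\cW,\cV')=0$. Also $\Ext^1(\cV',-)$ is a quotient of $\Ext^1(\cW',-)$, so it vanishes on $\cV'\oplus\cW$. Hence this bundle is tilting. It pushes forward to the right mutation of $M_A$.

If $v\cdot\beta<m$, apply the same argument to the tilting bundle $\cP^*$, whose slopes are the negatives of those of $\cP$, and then dualise. This realises the left mutation. In both cases we are done by \ref{IW}(2).
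\end{proof}

A vector bundle $\cV$ is \emph{rigid} if $\Ext^1(\cV,\cV)=0$.

\begin{lemma}\label{unique}\
\begin{enumerate}
\item A globally generated bundle of rank $r$ is an extension of its determinant by $\cO^{r-1}$.
\item Rigid bundles with the same rank and determinant are isomorphic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The closed fibre has dimension one, so $r-1$ general sections are independent at all of its points. By properness they are independent everywhere.

(2) After twisting, (1) presents the two bundles $\cV_0,\cV_1$ by classes $e_0,e_1$ in the same extension group. The class $(1-s)e_0+se_1$ defines a bundle $\cV$ on $X\times\mathbb A^1$. Multiplication by $s$ on the finitely generated $R[s]$-module $\Ext^1(\cV_0\boxtimes\cO,\cV)$ has cokernel $\Ext^1(\cV_0,\cV_0)=0$, so it is bijective. Hence the identity of $\cV_0$ lifts to a map $\cV_0\boxtimes\cO\to\cV$. For all but finitely many $s\in\CC$ this map is invertible along the closed fibre, and so $\cV_0\cong\cV_s$. Likewise $\cV_1\cong\cV_s$ for general $s$.
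\end{proof}

By Krull--Schmidt, the summand $\cV_v$ of $\cP_A$ with slope $v$ therefore depends only on $v$. For a real class $B$, let $\cW_B$ be the sum of the $\cV_v$ over the vertices of the smallest closed face containing $B$. Since $B$ is a positive convex combination of these vertices, \eqref{RR} gives
\begin{equation}\label{bary}
\chi_B=\sum c_v\,\chi(\cV_v,-)\quad\text{with all }c_v>0.
\end{equation}
If $B$ is rational, a sum of these $\cV_v$ with positive multiplicities has slope $B$. Together with \ref{unique}, this proves the following.

\begin{cor}\label{rigid}
For every rational $B$ there are rigid bundles of slope $B$. They have the same indecomposable summands as $\cW_B$, and they are tilting exactly when $B$ lies on no wall.
\end{cor}

\subsection{Semistable Sheaves}\label{semistable section}
We first describe the torsion class of $\cP_A$. Torsion pairs in this setting are studied systematically by Shimpi \cite{Sh}.

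\begin{lemma}\label{torsion}
Let $B\in A$ and let $E$ be a coherent sheaf. Then $\Ext^1(\cP_A,E)=0$ if and only if $\chi_B(Q)>0$ for every non-zero quotient $Q$ of $E$ supported on the curves. In particular, if $B'\in A'$ and $B'-B$ is nef, then $\Ext^1(\cP_A,\cP_{A'})=0$.
\end{lemma}
\begin{proof}
Vanishing of $\Ext^1(\cP_A,-)$ passes to $Q$, and then $\Hom(\cP_A,Q)\neq0$. So \eqref{bary} gives one direction.

If $\Ext^1(\cP_A,E)\neq0$, then by Nakayama the same holds for $E/\mathfrak mE$. Let $E'\subseteq E/\mathfrak mE$ be the sum of the images of all maps from $\cP_A$, with quotient $Q$. Since $\Ext^1(\cP_A,E')=0$, we have $\Hom(\cP_A,Q)=0$ and $\Ext^1(\cP_A,Q)\neq0$. Hence $\chi_B(Q)<0$.

The last statement follows because $\chi_B\geq\chi_{B'}$ on sheaves.
\end{proof}

A sheaf $E$ supported on the curves is \emph{$B$-semistable} if $\chi_B(E)=0$ and $\chi_B\leq0$ on its subsheaves. These sheaves form an abelian category $\cS_B$, whose simple objects are the \emph{$B$-stable} sheaves.

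Fix an ample class $h$, and let $A$ be the alcove containing $B-\varepsilon h$ for small $\varepsilon>0$. Set $\Lambda_B^{\df}=\Lambda_A/[\cW_B]$, the quotient by the maps that factor through $\add\cW_B$. This algebra vanishes on the punctured spectrum, so it is finite dimensional.

\begin{prop}\label{semistable}
The functor $\Psi_A$ restricts to an equivalence $\cS_B\simeq\operatorname{mod}\Lambda_B^{\df}$. Thus there is one $B$-stable sheaf $S$ for each facet of $A$ containing $B$, and $B'\mapsto\chi_{B'}(S)$ is an equation for that facet. In particular $\cS_B\neq0$ if and only if $B$ lies on a wall.
\end{prop}
\begin{proof}
Let $E\in\cS_B$. Its non-zero quotients have $\chi_B\geq0$, and hence $\chi_{B-\varepsilon h}>0$. By \ref{torsion}, $\Psi_AE$ is a module. Then $\chi_B(E)=0$ and \eqref{bary} force $\Hom(\cW_B,E)=0$, so it is a $\Lambda_B^{\df}$-module.

Conversely, if $S$ corresponds to a simple $\Lambda_B^{\df}$-module then $\chi_B(S)=0<\chi_{B-\varepsilon h}(S)$. So $h\cdot[S]>0$, and $S$ is a sheaf by \ref{tilting}. Every $\Lambda_B^{\df}$-module therefore corresponds to a sheaf $E$ with $\RHom(\cW_B,E)=0$. Subsheaves of $E$ receive no maps from $\cW_B$, so $E\in\cS_B$ by \eqref{bary}.
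\end{proof}

The projective covers of the stable sheaves in $\cS_B$ are their universal iterated extensions. Their sum is thus the universal noncommutative deformation of the stable sheaves, in the sense of \cite{K3}.

\section{Monodromy on $\cM$}

This section proves \ref{main}. We globalise the bundles of \ref{rigid}, use them to compare models, and then compute the loops around $\Delta$.

\subsection{Models and the Discriminant}\label{models}
A \emph{flopping contraction} is a birational morphism $f\colon Y\to Z$ to a normal variety projective over $T$, which contracts no divisor and has $K_Y=f^*K_Z$. Isomorphisms are allowed. Then $Z$ is terminal, and $f$ lifts to a representable projective morphism of canonical covering stacks. For each point $p\in Z$ with a one-dimensional fibre, base change to the completed index one cover gives a contraction $X_p\to\Spec R_p$ as in \S\ref{local}. We call these the \emph{formal fibres}. A class $B\in N^1$ is \emph{regular for $Z$} if it lies on no wall of any $X_p$.

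Let $D$ be a line bundle with $D\cdot\beta\neq0$ for all restricted roots of all $X_p$. By \ref{IW}(1), $D$ is ample on a unique iterated flop of each $X_p$. Finite generation can be checked after completion, so $Y_D=\operatorname{Proj}_Z\bigoplus_k f_*D^k$ exists and has these flops as its formal fibres. It is terminal, and strict transform identifies $\Pic Y_D$ with $\Pic Y$. A numerically trivial line bundle descends to $Z$, so the spaces $N^1$ are identified too.

A \emph{model} is a variety obtained from $Y$ by iterating this operation, with $Z$ allowed to change, together with its birational map from $Y$. Any model with a morphism to $Z$ is of the form $Y_D$. Let $\cK\subseteq N^1$ consist of the classes $\omega$ that are pulled back from an ample class along a flopping contraction $Y'\to Z_\omega$ of some model. Let $\Delta$ consist of the points $B+\ii\omega$ such that $B$ is not regular for $Z_\omega$. By \ref{semistable} this agrees with the description in the introduction.

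\begin{lemma}\label{cone}
Let $\omega\in\cK$.
\begin{enumerate}
\item The variety $Z_\omega$ depends only on $\omega$.
\item Every $\omega'$ near $\omega$ lies in $\cK$, and $Z_{\omega'}\dashrightarrow Z_\omega$ is a morphism.
\item Near $B+\ii\omega$, the set $\Delta$ is the union of the loci $t\cdot\beta\in\ZZ$, where $\beta$ runs over the restricted roots of the formal fibres over $Z_\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the negativity lemma, a birational map which is an isomorphism in codimension one and matches two ample classes is an isomorphism.

(2) The hyperplanes $D\cdot\beta=0$ cut $N^1$ into finitely many relatively open rational polyhedral cones $\sigma$. Each is a face of the nef cone over $Z_\omega$ of some model. Nef line bundles on formal fibres are globally generated. So $\sigma$ defines a contraction of that model to some $Z_\sigma\to Z_\omega$, and consists of relatively ample classes on $Z_\sigma$. As the closure of $\sigma$ is finitely generated, $\omega+D$ is ample on $Z_\sigma$ for all $D\in\sigma$ in a neighbourhood of zero.

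(3) The $B'$-semistable sheaves over $Z_{\omega'}$ are those over $Z_\omega$ with $\omega'\cdot[E]=0$. By \ref{semistable}, a stable one cuts out a wall $B'\cdot\beta=m$ with $\beta$ proportional to its cycle, so $\omega'\cdot\beta=0$. Conversely, suppose that $B'\cdot\beta=m$ and $\omega'\cdot\beta=0$. Then $B'$ lies in a closed facet contained in this wall. The stable sheaf of that facet is $B'$-semistable, and its cycle is proportional to $\beta$.
\end{proof}

\subsection{Equivalences from $B$-fields}
Fix a flopping contraction $f\colon Y\to Z$ and a rational class $B$. A \emph{$B$-bundle} is a non-zero vector bundle on $Y$ which is rigid of slope $B$ on every formal fibre.

\begin{prop}\label{exist}
There exist $B$-bundles. The strict transform of a $B$-bundle to any model over $Z$ is again a $B$-bundle.
\end{prop}
\begin{proof}
The second statement can be checked on formal fibres, where it is \ref{tilting} and \ref{rigid}.

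For existence, suppose first that $Y$ is Gorenstein. For sufficiently divisible $r$ there is a line bundle $D$ of class $rB$, and by \ref{rigid} there are rigid bundles $\cP_p$ on the $X_p$ with rank $r$ and determinant $D$. After twisting by an ample line bundle we may assume that they are globally generated. By \ref{unique}(1) they are given by classes in $\mathrm H^1(X_p,D^{-1})^{r-1}$.

The sheaf $\mathbf R^1f_*D^{-1}$ has finite length. So for sufficiently ample $H$ on $Z$, the map
\[
\mathrm H^1(Y,D^{-1}\otimes f^*H)\to\bigoplus_p\mathrm H^1(X_p,D^{-1})
\]
is surjective. This follows from the Leray spectral sequence and Serre vanishing, applied on a projective compactification if necessary. Lifting the classes gives an extension of $D$ by $(f^*H)^{\oplus r-1}$ which restricts to each $\cP_p$.

In general, let $k$ be the index of $K_Z$ and put $L=\omega_Z\otimes H$ with $H$ sufficiently ample. Choose a section of $L^k$ vanishing at no point $p$ and at no non-Gorenstein point. Its $k$th root defines a finite flat cover of the stack of $Z$, which is \'etale over these points. The cover is a scheme, because the stabilisers act faithfully on the fibres of $L$. Run the argument above on the base change of $Y$ to this cover, and push the resulting bundle down to $Y$. On each $X_p$ we obtain a sum of rigid bundles of slope $B$, and this sum is rigid by \ref{rigid}.
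\end{proof}

Now let $B$ be regular for $Z$, and let $\cP$ be a $B$-bundle. Put $M=f_*\cP$ and $\cA=\sEnd(M)$. For each model $f'\colon Y'\to Z$, the strict transform $\cP'$ satisfies $\mathbf Rf'_*\sEnd(\cP')=\cA$, and
\[
\Psi'=\mathbf Rf'_*\sHom(\cP',-)\colon\Db(Y')\to\Db(Z,\cA)
\]
is an equivalence. Indeed, as in \cite[3.3.1]{V} this can be checked after completing at each closed point of $Z$, where it follows from \ref{tilting}. For two models over $Z$, define
\[
\Phi_B=(\Psi'')^{-1}\circ\Psi'\colon\Db(Y')\to\Db(Y'').
\]
This functor is the identity away from the contracted curves. It sends any bundle lying in $\add\cP'$ on each formal fibre to its strict transform.

\begin{prop}\label{properties}\
\begin{enumerate}
\item $\Phi_B$ depends only on the alcoves containing $B$. In particular it is defined for real regular $B$.
\item For three models over $Z$, the composite $\Db(Y')\to\Db(Y'')\to\Db(Y''')$ of the functors $\Phi_B$ is again $\Phi_B$.
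\item If $Y'$ and $Y''$ both map to $Z'$, and $Z'$ maps to $Z$, then the functors $\Phi_B$ formed over $Z'$ and over $Z$ agree.
\item $\Phi_{B+L}(-\otimes L)\cong\Phi_B(-)\otimes L$ for all $L\in\Pic Y$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By \ref{rigid}, two choices $\cP_1,\cP_2$ have the same summands on every formal fibre. The corresponding functors $\Psi'$ differ by the Morita equivalence given by $\sHom(M_1,M_2)$, and this does not depend on the model.

Part (2) is immediate, and (4) follows by using $\cP\otimes L$.

(3) Factor $f'$ as $g\circ u$ with $u\colon Y'\to Z'$. By the Leray spectral sequence, $g_*\mathbf R^1u_*\sEnd(\cP')$ is a quotient of $\mathbf R^1f'_*\sEnd(\cP')=0$. The support of $\mathbf R^1u_*\sEnd(\cP')$ is finite over $Z$, so this sheaf vanishes. Thus $\cP'$ is also a $B$-bundle over $Z'$, and $B$ is regular for $Z'$ by \ref{semistable}. On both models, the functor $\Psi$ over $Z$ is the functor $\Psi$ over $Z'$ followed by the same $\mathbf Rg_*$. The claim follows.
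\end{proof}

\subsection{The Action}
The group $\Pic Y\rtimes G$ acts on $\cU$, with line bundles translating the real part. Fix $t_0\in\cU$ whose imaginary part is ample on $Y$. An element of $\pi_1(\cM)$ is a pair $(g,c)$, where $g\in\Pic Y\rtimes G$ and $c$ is a homotopy class of paths from $t_0$ to $g^{-1}t_0$.

\begin{thm}\label{action}
Every path $c$ in $\cU$ from the ample cone of $Y'$ to that of $Y''$ determines an equivalence $\Phi_c\colon\Db(Y')\to\Db(Y'')$. It depends only on the homotopy class of $c$, and is compatible with concatenation. The rule $\rho(g,c)=g_*\circ\Phi_c$ defines a homomorphism $\pi_1(\cM)\to\Auteq\Db(Y)$, where line bundles act by tensor product.
\end{thm}
\begin{proof}
Attach to $t=B+\ii\omega\in\cU$ the models over $Z_\omega$. By \ref{properties}(2), the functors $\Phi_B$ identify their derived categories transitively. By \ref{cone} and \ref{properties}(1),(3), the point $t$ has a neighbourhood $O_t$ with the following property: the models attached to any $t'\in O_t$ are among those attached to $t$, with the same identifications.

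Subdivide $c$ so that each piece lies in some $O_t$, choose an attached model at each division point, and compose the identifications. By the property above, the result is unchanged if we alter these models or refine the subdivision. It is also independent of the chosen $O_t$, since after refining we can compute each piece using one of its own points. A loop inside a single $O_t$ gives the identity, so subdividing a homotopy into small squares proves homotopy invariance.

The construction commutes with $G$ by transport of structure, and with $\Pic Y$ by \ref{properties}(4). Hence $\rho$ is a homomorphism.
\end{proof}

Now let $t=B+\ii\omega\in\Delta$, let $f\colon Y\to Z=Z_\omega$ be any model over $Z_\omega$, and let $h$ be ample on it. Write $\Tw$ for the monodromy of the small clockwise circle $t+\varepsilon e^{\ii\theta}h$, based at $t+\ii\varepsilon h$. The circle passes to $Y^+=Y_{-h}$ at $B_+=B+\varepsilon h$ and returns at $B_-=B-\varepsilon h$. Thus
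\begin{equation}\label{Tw}
\Tw=\Phi_{B_-}^{-1}\circ\Phi_{B_+}.
\end{equation}

\begin{thm}\label{twist}
There is a perfect sheaf $\cE$, supported on the contracted curves and restricting to a projective generator of $\cS_B$ on every formal fibre, and a functorial triangle
\[
\mathbf Rf_*\mathbf R\sHom(\cE,-)\otimes^{\mathbf L}_{f_*\sEnd\cE}\cE\to\mathrm{Id}\to\Tw\to.
\]
\end{thm}
This is the meaning of the triangle in \ref{main}. When $Y$ is Gorenstein, the first term is $\RHom_Y(\cE,-)\otimes^{\mathbf L}_{\End\cE}\cE$, and by Morita invariance $\cE$ can be taken to be the universal noncommutative deformation.

\begin{proof}
Choose bundles $\cP_\pm$ defining $\Phi_{B_\pm}$, with associated $M_\pm$, $\cA_\pm$ and functors $\Psi_\pm$ on $Y$. Put $J_+=\sHom(M_-,M_+)$ and $J_-=\sHom(M_+,M_-)$. The class $B_+-B_-$ is ample on $Y$, and its negative is ample on $Y^+$ over $Z$. By \ref{torsion}, the bundle $\cP_+$ on $Y$ corresponds to the $\cA_-$-module $J_+$, and the bundle $\cP_-$ on $Y^+$ corresponds to the $\cA_+$-module $J_-$. Therefore
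\[
\Psi_-\circ\Tw\circ\Psi_-^{-1}\cong\mathbf R\sHom_{\cA_-}(I,-),\qquad I=J_-\otimes^{\mathbf L}_{\cA_+}J_+.
\]
Composition gives a bimodule map $I\to\cA_-$, which is an isomorphism away from the points $p$. We claim that on each formal fibre it identifies $I$ with the ideal $[\cW_B]$.

By \ref{tilting} on $Y^+$, the group $\Ext^2(J_-,-)$ vanishes on simples, so $J_-$ has projective dimension at most one. Hence $I$ is a complex of two modules in $\add J_+$, in degrees $-1$ and $0$. These are reflexive over $R_p$. The differential is generically injective, so it is injective, and its cokernel has depth at least one. Thus $I$ is a module with no finite length submodule, and so it embeds in $\cA_-$. Its image contains $[\cW_B]$, since $\cW_B\in\add\cP_+$.

If the image were larger then, by \ref{semistable}, $I$ would surject onto $\Psi_-S$ for some $B$-stable $S$. But
\[
\Hom(I,\Psi_-S)=\Hom(J_-,\Hom(\cP_+,S))=0.
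\]
Indeed, by \ref{torsion} a non-zero image of $\cP_+$ in $S$ would have $\chi_B\geq\chi_{B_+}>0$, contradicting stability. This proves the claim.

Set $\cE=\Psi_-^{-1}(\cA_-/I)$. By \ref{semistable} it is a sheaf, and a projective generator of each $\cS_B$. It is perfect because $J_+$, and hence $I$, is perfect. Applying $\mathbf R\sHom_{\cA_-}(-,\Psi_-x)$ to $I\to\cA_-\to\cA_-/I$ gives the triangle.
\end{proof}

\begin{remark}\label{calibration}
Take one curve $C$ of length $\ell$ over a complete local base. The restricted roots are $C,\dots,\ell C$, so the walls are the fractions with denominator at most $\ell$. Hence $\cM$ is the cylinder $\CC/\ZZ$ with $\sum_{a\leq\ell}\varphi(a)=1,2,4,6,10,12$ points removed. The $\cV_v$ and the stable sheaves, listed in the order of their walls, are the two helices of \cite{DW}. For small negative $B$ the functor $\Phi_B$ is Van den Bergh's form \cite{V} of the flop functor. So \ref{action} and \ref{twist} recover \cite[1.3]{DW}.
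\end{remark}

\section{Crossing Divisorial Walls}\label{reflected section}

In this section $Y$ is a smooth projective Calabi--Yau $3$-fold and $T$ is a point. We consider all birational contractions $Y'\to Z$ of models whose fibres have dimension at most one. Let $\cK^+\supseteq\cK$ be the set of pullbacks $\omega$ of ample classes along such contractions. Any two models over $Z_\omega$ are connected by flops over $Z_\omega$ \cite{Ko}. The decomposition of the movable cone is locally finite in the big cone \cite[\S2]{K1}, so $Z_{\omega'}$ maps to $Z_\omega$ for all $\omega'\in\cK^+$ near $\omega$.

\subsection{Rigid Bundles Again}
Let $X$ be a formal fibre of $Y'\to Z$. Its general hyperplane section $X_0$ is still a crepant partial resolution of an ADE singularity \cite{R}. Hence $X_0$ is also a hyperplane section of a flopping contraction $X_1$, namely a general one-parameter deformation of $X_0$ \cite{P}.

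Bundles lift from $X_0$ to both $X$ and $X_1$, because $\mathrm H^2=0$. By Nakayama, a lift is rigid, or tilting, exactly when its restriction is. The proof of \ref{unique} applies to $X$ unchanged. So \ref{rigid} holds on $X$, with the walls of $X_1$.

Define regularity for $Z$ as before. The curves in the fibres lie in finitely many numerical classes, so this is an open condition. As in \ref{properties}(3), a bundle that is rigid over $Z$ is rigid over any intermediate contraction $Z'$. If it is tilting over $Z$ then it still generates over $Z'$. Hence regularity for $Z$ implies regularity for $Z'$.

\subsection{Reflection Functors}
Let $u\colon Y'\to Z'$ have relative Picard number one and contract a divisor $E$ to a curve. By Wilson \cite[3.1]{Wi}, this curve is smooth and $E$ is a conic bundle over it. As $\cO(-E)$ is $u$-generated, the conics are the scheme-theoretic fibres of $u$. Their class $\gamma$ has $E\cdot\gamma=-2$, and
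\[
s(B)=B+(B\cdot\gamma)E
\]
is a reflection.

On a formal fibre of $u$, Van den Bergh's tilting bundle is $\cO\oplus\cQ$. Here $\cQ$ has one summand for each curve, with determinant dual to that curve and rank equal to its multiplicity in the conic \cite[\S3.5]{V}. There are three cases.
\begin{itemize}
\item For a smooth conic, $\cQ=\cO(1)$ and $\cO(E)=\cO(-2)$.
\item For a pair of lines, $\cQ=\cO(1,0)\oplus\cO(0,1)$ and $\cO(E)=\cO(-1,-1)$.
\item For a double line, $\cQ$ has rank two and determinant $\cO(-E)$.
\end{itemize}
In all cases $\cQ^*\cong\cQ(E)$. A class $B\in N^1$ lies in the alcove of $\cO\oplus\cQ$ exactly when $0<B\cdot\gamma<1$. Dualising and twisting by $\cO(E)$ shows that $B$ is regular for $Z'$ exactly when $B\cdot\gamma\notin\ZZ$.

By \cite[3.3.1]{V} there is a bundle on $Y'$ with the same summands as $\cO\oplus\cQ$ on each formal fibre. Let $M$ be the reflexive hull of its pushforward. The endomorphism algebra of a relative tilting bundle for a crepant morphism is Cohen--Macaulay, by Grothendieck duality. So this bundle and its dual have endomorphism algebras $\sEnd(M)$ and $\sEnd(M^*)$. Since $\cQ^*\cong\cQ(E)$, the sheaves $M$ and $M^*$ have the same summands complete locally, and these algebras are Morita equivalent. Composing gives an autoequivalence $\Sigma$ of $\Db(Y')$. It is the identity away from $E$. On formal fibres it fixes $\cO$ and twists each summand of $\cQ$ by $\cO(E)$.

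If $2k<B\cdot\gamma<2k+1$, set $\Sigma_B=\Sigma(-\otimes\cO(kE))\otimes\cO(kE)$. For the other regular $B$, set $\Sigma_B=\Sigma_{sB}^{-1}$.

Now let $Z'$ map to a further contraction $Z$. The functors $\Sigma_B$, and the functors $\Phi_B$ for flops over $Z$, commute with flat base change over $Z$. So they act on formal fibres over $Z$.

\begin{lemma}\label{transport}
Let $B$ be rational and regular for $Z$, and let $\cP$ be a tilting bundle of slope $B$ on a formal fibre over $Z$. Then $\Phi_B\cP$ and $\Sigma_B\cP$ are tilting bundles, of slopes $B$ and $sB$ respectively.
\end{lemma}
\begin{proof}
Both are tilting complexes. Over the intermediate contraction $\cP$ is rigid of slope $B$, so $\Phi_B\cP$ is its strict transform, and this is a bundle.

For $\Sigma_B$, first let $0<B\cdot\gamma<1$. On each formal fibre of $u$ we have $\cP\cong\cO^a\oplus\cQ'$ with $\cQ'\in\add\cQ$, and $\rk\cQ'=\det\cP\cdot\gamma$. Its image is $\cO^a\oplus\cQ'(E)$. So $\Sigma\cP$ is a bundle whose determinant differs from that of $\cP$ by $(\det\cP\cdot\gamma)E$. The same argument applies to $\Sigma^{-1}$, and the remaining cases follow by twisting.
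\end{proof}

Since walls are rational, it follows that flops and reflections over $Z$ preserve regularity for $Z$.

\begin{prop}\label{relations}
Let $B$ be rational and regular for $Z$. Let $\Theta$ be a composite of flop functors, reflection functors and line bundle twists over $Z$, each taken at the current value of the slope, which returns $(Y',B)$ to itself. If $\Theta$ is the identity away from the exceptional locus, then $\Theta\cong\mathrm{Id}$.
\end{prop}
\begin{proof}
Let $\cP$ be a tilting bundle of slope $B$ on a formal fibre, and $\Lambda=\End\cP$. By \ref{transport} and \ref{unique} there is an isomorphism $\Theta\cP\cong\cP$. Away from the exceptional locus this is an automorphism of $\cP$, and so it is a unit of the reflexive algebra $\Lambda$. The automorphism of $\Lambda$ induced by $\Theta$ is conjugation by this unit. Hence $\Theta$ preserves the isomorphism class of every object corresponding to a $\Lambda$-module.

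In particular $\Theta\cO_y\cong\cO_y$ for all closed points $y\in Y'$. Therefore $\Theta\cong-\otimes L$ for a line bundle $L$ \cite[5.14, 5.23]{Hu}. Now $L$ is trivial away from the exceptional locus, and it is numerically trivial over $Z$ because $\cP\otimes L\cong\cP$. By the negativity lemma $L$ is trivial.
\end{proof}

\subsection{The Reflected Moduli Space}
Let $W\subseteq\mathrm{Aut}(\Pic Y)$ be generated by the reflections $s$ on all models, and let $W_\omega$ be generated by those over $Z_\omega$. The group $W_\omega$ is finite. Indeed, let $H$ be the pullback of a very ample class on $Z_\omega$. The form $D\cdot D'\cdot H$ is the same on all models over $Z_\omega$, and it is negative definite on the lattice of exceptional divisors. The generators are orthogonal reflections in elements of this lattice, and they preserve it.

Let $\cU^+$ be the set of $B+\ii\omega$ with $\omega\in\cK^+$ and $B$ regular for $Z_\omega$. Following \cite{M}, glue reflected copies of $\cU^+$ by setting
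\[
\cU^{\mathrm{ref}}=(W\times\cU^+)/\sim,\qquad (ww',B+\ii\omega)\sim(w,w'B+\ii\omega)\quad\text{for }w'\in W_\omega.
\]
The group $\Pic Y\rtimes(W\rtimes G)$ acts, with $L\cdot(w,t)=(w,t+w^{-1}L)$. Let $\cM^{\mathrm{ref}}$ be the orbifold quotient.

\begin{thm}\label{reflected}
The homomorphism $\rho$ factors through a homomorphism $\pi_1(\cM^{\mathrm{ref}})\to\Auteq\Db(Y)$, in which crossing a divisorial wall at $B$ acts by $\Sigma_B$.
\end{thm}
\begin{proof}
Attach to each point of $\cU^{\mathrm{ref}}$ the pairs consisting of a representative $(w,B+\ii\omega)$ and a model over $Z_\omega$. Any two such pairs are joined by a chain of flops and reflections over $Z_\omega$. By \ref{relations}, applied at a nearby rational slope, the resulting equivalence does not depend on the chain.

Each point has finitely many representatives, and $W_{\omega'}\subseteq W_\omega$ for $\omega'$ near $\omega$. So these identifications are locally constant, and the proof of \ref{action} assigns equivalences to homotopy classes of paths. The group $W$ only relabels the representatives, and $G$ acts by transport of structure. Compatibility with $\Pic Y$ is the relation $\Sigma_{B+L}(-\otimes L)\cong\Sigma_B(-)\otimes sL$, which is another case of \ref{relations}.
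\end{proof}

\section{Applications to Curve Invariants and Faithfulness}

We finally compute the action of the twists on K-theory, deduce \ref{intro quantum}, and show that $\rho$ can have a kernel.

\subsection{Deformation Algebras}
Let $X\to\Spec R$ be as in \S\ref{local}, with $X$ smooth. We use the following facts from \cite{BKL,NW}. The contraction has a flat deformation over $\CC[[s]]$ whose generic fibre contracts only disjoint $(-1,-1)$-curves. After a finite base change these are all defined over $\CC((s))$. The number that specialise to the class $\beta$ is the Gopakumar--Vafa invariant $n_\beta$, and it is non-zero exactly when $\beta$ is a restricted root.

For $E$ supported on the curves, put $\cl E=([E],\chi(E))$. At $B=0$ the next result is Toda's formula for contraction algebras \cite{T3,HT,NW}, and the idea of deforming the algebra comes from there.

\begin{prop}\label{Toda}
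Let $S_i$ be the $B$-stable sheaves, with projective covers $\cE_i$ in $\cS_B$. Then
\[
\sum_i\cl\cE_i\otimes\cl S_i=\sum_{B\cdot\beta=m\in\ZZ}n_\beta\,(\beta,m)\otimes(\beta,m).
\]
In particular, for a single curve $C$ and a wall $B$ of denominator $a$, we have $\dim\Lambda_B^{\df}=\sum_{k\geq1}k^2n_{kaC}$.
\end{prop}
\begin{proof}
Moving $B$ within its face, we may assume that it is rational. Keep the notation of \ref{semistable}, and write $\Gamma=\Lambda_B^{\df}$. The summands of $\cP_A$ lift to the deformation, and their sum stays rigid. Its endomorphism algebra $\tilde\Lambda$ is a flat deformation of $\Lambda_A$. Let $\tilde\Gamma$ be the quotient by the idempotent $e$ of $\cW_B$. Then $\tilde\Gamma/s=\Gamma$, so $\tilde\Gamma$ is generated over $\CC[[s]]$ by $\dim\Gamma$ elements.

We claim that $\tilde\Gamma$ is free. As $\operatorname{mod}\Gamma$ is closed under extensions, $\Ext^1_{\Lambda_A}(\Gamma,\Gamma)=0$. By Serre duality on $X$, $\Ext^2_{\Lambda_A}(\Gamma,\Gamma)=0$. So $\Gamma$ lifts to a $\tilde\Lambda$-module that is free over $\CC[[s]]$. By Nakayama this module is cyclic and killed by $e$. It is thus a quotient of $\tilde\Gamma$ of rank $\dim\Gamma$, and the claim follows.

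We can therefore compute dimensions on the generic fibre. On the formal neighbourhood of a $(-1,-1)$-curve, a rigid bundle is a sum of line bundles of at most two consecutive degrees. Let the curve have class $\beta$, and set $m=\lceil B\cdot\beta\rceil$. Comparing slopes, the lift of $\cP_A$ has summands $\cO(m-1)$ and $\cO(m)$ there. If $B\cdot\beta\neq m$ then so does the lift of $\cW_B$, and the curve contributes nothing. If $B\cdot\beta=m$ then the lift of $\cW_B$ involves only $\cO(m)$. Since $\End(\cO(m-1))/[\cO(m)]$ is the ground field, the curve contributes a matrix algebra. In it, the idempotent $e_i$ of a summand $\cV_i$ has rank
\[
a_i(\beta)=m\rk\cV_i-\det\cV_i\cdot\beta,
\]
the multiplicity of $\cO(m-1)$. Hence $\dim e_i\Gamma e_j=\sum n_\beta\,a_i(\beta)a_j(\beta)$, summed over $\beta$ with $B\cdot\beta\in\ZZ$.

This dimension is the multiplicity of $S_j$ in $\cE_i$. The summands of $\cP_A$ and the simples are dual bases for the pairing \eqref{RR}, so $\sum_ia_i(\beta)\cl S_i=(\beta,m)$. The formula follows. For a single curve, the class of the stable sheaf belongs to a basis and so is primitive, which gives the last statement.
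\end{proof}

\subsection{Quantum Monodromy}
Let $Y$ be a smooth projective Calabi--Yau $3$-fold, with Euler number $e(Y)$ and genus zero Gromov--Witten invariants $N_\gamma$. For $E\in\Db(Y)$ of rank $r$ and first Chern class $D$, set
\begin{gather*}
F_Y(t)=\frac1{(2\pi\ii)^3}\Big(-\tfrac12\zeta(3)e(Y)+\sum_{\gamma\neq0}N_\gamma e^{2\pi\ii\,t\cdot\gamma}\Big),\\
\Pi_Y(E)=\int_Ye^{-t}\operatorname{ch}(E)\sqrt{\operatorname{td}Y}+(2r+\partial_{D-rt})F_Y(t).
\end{gather*}
These are the periods of the quantum connection in the integral structure of \cite{I}. They determine the numerical class of $E$, and they are equivariant for $\Pic Y\rtimes G$.

Let $Y\to Z\leftarrow Y^+$ correspond to a codimension one wall of $\cK$, and let $\beta$ run over the restricted roots of its formal fibres. The contracted classes contribute $(2\pi\ii)^{-3}\sum n_\beta\Li_3(e^{2\pi\ii\,t\cdot\beta})$ to $F_Y$. They contribute the same expression to $F_{Y^+}$, with $-\beta$ in place of $\beta$ in the exponent \cite{BKL,NW}. All other terms of $F_Y$ and $F_{Y^+}$ agree \cite{LR}. As in \cite{LR}, \emph{continuation} across the wall means analytic continuation of the trilogarithms, with the other terms left as they are. No convergence is assumed.

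Every path in $\cU$ can be moved so as to cross only codimension one walls. So the following proves \ref{intro quantum}.

\begin{thm}\label{quantum}
Continuation across the wall at a regular class $B$ takes $\Pi_Y(E)$ to $\Pi_{Y^+}(\Phi_BE)$.
\end{thm}
\begin{proof}
Put $b(y)=y(y-1)(2y-1)/12$ and $y_\beta=t\cdot\beta-\lfloor B\cdot\beta\rfloor$. The inversion formula
\[
\Li_3(e^{2\pi\ii y})-\Li_3(e^{-2\pi\ii y})=-(2\pi\ii)^3b(y)\qquad(0<\operatorname{Re}y<1)
\]
shows that $F_Y$ continues to $F_{Y^+}-\sum n_\beta b(y_\beta)$. The functor $\Phi_B$ preserves $r$ and $D$. Writing $d_\beta=(D-rt)\cdot\beta$, we must therefore prove that
\begin{multline}\label{goal}
\int_{Y^+}e^{-t}\operatorname{ch}(\Phi_BE)\sqrt{\operatorname{td}Y^+}-\int_Ye^{-t}\operatorname{ch}(E)\sqrt{\operatorname{td}Y}\\
=-\sum n_\beta\big(2r\,b(y_\beta)+d_\beta\,b'(y_\beta)\big).
\end{multline}

\emph{Step 1.} We compute $\delta_B(E)=\chi(\Phi_BE)-\chi(E)$. For small ample $B$ we have $\Phi_B\cO=\cO$, so $\delta_B=0$. Let $B_\pm$ lie on either side of a non-regular class $B_0$. By \eqref{Tw} and \ref{twist},
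\[
\delta_{B_+}(E)-\delta_{B_-}(E)=-\sum_i\chi(\cE_i,E)\,\chi(\Phi_{B_-}S_i),
\]
where $\chi(\cE_i,E)=D\cdot[\cE_i]-r\chi(\cE_i)$. The right hand side vanishes when $E$ is supported on curves. So $\delta_B$ vanishes on such $E$ for all $B$, and $\chi(\Phi_{B_-}S_i)=\chi(S_i)$. By \ref{Toda}, the jump is then $\sum n_\beta\,m(rm-D\cdot\beta)$, summed over $\beta$ with $B_0\cdot\beta=m\in\ZZ$. Adding the jumps gives
\[
\delta_B(E)=\sum n_\beta\,q(r,D\cdot\beta,\lfloor B\cdot\beta\rfloor),
\]
where $q(r,d,k)=\tfrac r6k(k+1)(2k+1)-\tfrac d2k(k+1)$.

\emph{Step 2.} Let $t$ be the class of a line bundle $L$. By \ref{properties}(4) and Step 1,
\begin{align*}
\chi(\Phi_BE\otimes L^{-1})-\chi(E\otimes L^{-1})&=\delta_{B-L}(E\otimes L^{-1})=\sum n_\beta\,q(r,d_\beta,-y_\beta)\\
&=-\sum n_\beta\big(2r\,b(y_\beta)+d_\beta\,b'(y_\beta)\big)+\tfrac1{12}\sum n_\beta d_\beta.
\end{align*}
For $E=\cO$ and small ample $B$, this equals $\frac16\sum n_\beta((t\cdot\beta)^3-t\cdot\beta)$. Comparing linear terms with Riemann--Roch gives $c_2(Y^+)-c_2(Y)=2\sum n_\beta\beta$ on $N^1$.

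For general $E$, Riemann--Roch shows that the difference of Euler characteristics exceeds the left hand side of \eqref{goal} by
\[
\tfrac1{24}(c_2(Y^+)-c_2(Y))\cdot(D-rt)=\tfrac1{12}\sum n_\beta d_\beta.
\]
So \eqref{goal} holds for integral $t$. Both sides are polynomials, so it holds for all $t$.
\end{proof}

\subsection{Failure of Faithfulness}
The following $3$-fold resolves a determinantal quintic. Its movable cone is studied in \cite{HoT}.

\begin{prop}\label{unfaithful}
Let $Y\subset\PP^4\times\PP^4$ be cut out by five general forms of bidegree $(1,1)$. Then $\rho$ is not injective.
\end{prop}
\begin{proof}
By Lefschetz, $Y$ has Picard number two. Each projection contracts finitely many $(-1,-1)$-lines to the nodes of a quintic, and these two contractions give the walls of the ample cone.

The two exceptional loci are disjoint. Otherwise $Y$ contains $(\{x\}\times l)\cup(l'\times\{y\})$, where $l,l'$ are lines with $x\in l'$ and $y\in l$. Such configurations form a family of dimension $14$. Each imposes three conditions on each of the five forms, so a general $Y$ contains none.

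Consider the two loops of \ref{twist} at $B=0$, one on each wall. Each acts by the product of the spherical twists in $\cO_C(-1)$, over the lines $C$ contracted at that wall. These objects are mutually orthogonal, so the two functors commute \cite{ST}.

On the other hand, $\cU$ is a union of convex tubes over the chambers of $\cK$, joined along disjoint convex strips over the walls. So $\pi_1(\cU)$ is the fundamental group of the graph with a vertex for each chamber and an edge for each strip. Our loops are cycles of length two with no common edge, and hence they generate a free group of rank two. Since $\pi_1(\cU)\subseteq\pi_1(\cM)$, their commutator is a non-trivial element of $\ker\rho$.
\end{proof}

\end{document}
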